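\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\mbar}{\overline{\MM}}
\newcommand{\Ab}{\overline{A}}
\newcommand{\gb}{\bar\gamma}
\newcommand{\wt}{\widetilde}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Fer}{\operatorname{Fer}}
\newcommand{\olog}{\omega_{\log}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
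\newtheorem*{rem}{Remark}

\begin{document}

\title[Witten's top Chern class and Chow motives]
{Witten's top Chern class in all sectors modulo rational equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every quasi-homogeneous isolated singularity and every finite group of
graded symmetries containing the grading element, abelian or not, we construct
Witten's top Chern class in all sectors and prove the axioms of a spin virtual
class in Chow groups. This gives a field theory whose state space is a Chow
motive. It is strictly finer than its cohomological realization: a four-point
class of a ternary form is the Gross--Schoen cycle, and a genus one class of a
ternary cubic is not tautological.
\end{abstract}
\maketitle

\section{Introduction}

Witten's conjecture on the Gelfand--Dickey hierarchies~\cite{W} involves a
class on the moduli space of curves with an $r$-th root $L$ of the canonical
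bundle. This class stands in for the top Chern class of $-R\pi_*L$. Its
expected properties were listed by Jarvis, Kimura and Vaintrob~\cite{JKV}.
Polishchuk and Vaintrob~\cite{PV} constructed it as a Chow class and proved
these properties except for some vanishing statements, which were supplied by
Polishchuk~\cite{P}. Thus the $r$-spin theory exists modulo rational
equivalence, as Gromov--Witten theory does in the formulation of Behrend and
Manin~\cite{BM}.

Fan, Jarvis and Ruan~\cite{FJR} extended the theory, by analytic methods, from
$x^r$ to a quasi-homogeneous polynomial $W$ on a vector space $V$ with a finite
group $G$ of diagonal symmetries. Each marked point or node now has a monodromy
$\gamma\in G$, called \emph{narrow} if $V^\gamma=0$ and \emph{broad} otherwise.
When all markings are narrow, Chang, Li and Li~\cite{CLL} constructed the class
in Chow groups and identified it with the earlier ones. For broad markings
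there are algebraic constructions through Hochschild homology of matrix
factorizations~\cite{PV2} and through intersection homology~\cite{KL}. Favero
and Kim~\cite{FK} gave a cohomological construction which also allows
non-abelian groups. The work closest to ours is that of Chang, Kiem and
Li~\cite{CKL}. They use blow-ups to produce algebraic virtual cycles whose
integral transforms on cohomology give the theory of~\cite{KL}.

The gluing law of these field theories contracts classes in the vanishing
cohomology of $W|_{V^\gamma}$, which are usually not algebraic. To our
knowledge, no such law has been proved in Chow groups for general $W$. The gap
affects the narrow classes too, since a curve with narrow markings can have
broad nodes.
\medskip

Here we prove the axioms in Chow groups for every $W$, in every sector, and
without assuming that $G$ is abelian. Let $d$ be the degree of $W$. For broad
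$\gamma$, let $Y_\gamma$ be the hypersurface $W=0$ in the weighted projective
stack $\P(V^\gamma)$, and for narrow $\gamma$ let it be a point. We construct a
Chow class $c$ on the product of the moduli space of spin curves with
$Y_{\gamma_1}\times\dots\times Y_{\gamma_n}$. The idea of using an algebraic
kernel is taken from~\cite{CKL}. Our main result, Theorem~\ref{main}, says that
$c$ satisfies the axioms of symmetry, concavity, vanishing, cutting edges,
forgetting tails, sums of singularities, deformation and descent modulo
rational equivalence. At a broad node the gluing law reads
$$\sum_{\lambda^d=-1}\rho_\lambda^*\,c=-\int_{Y_\gamma}\Delta^*\wt c .$$
Here $\rho_\lambda$ are $d$ ways of gluing the spin structure, $\wt c$ is the
class of the curve cut at the node, and $\Delta$ is the diagonal of $Y_\gamma$.
For $W=x^r$ the hypersurface is empty, and we recover the theorems
of~\cite{PV} and~\cite{P}. In general we obtain a field theory on
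$\mbar_{g,n}$ with values in Chow motives (Corollary~\ref{cohft}).

The proof has two ingredients. The first is a residue formula for the
isotropic section of~\cite{PV}, under which gluing of curves becomes an
equality of cycles. The second is a rational equivalence, given by the identity
$W(t_1x)+W(t_2x)=(t_1^d+t_2^d)W(x)$, which replaces the gluing conditions by the
diagonal of $Y_\gamma$.

The Chow class is not determined by its cohomology class. For the Fermat
quartic in three variables, one of the four-point classes is homologically
trivial but not algebraically trivial (Corollary~\ref{ceresa}). Pandharipande,
Pixton and Zvonkine~\cite{PPZ} asked whether the $r$-spin class is tautological
in the Chow ring of $\mbar_{g,n}$. Theorem~\ref{nontaut} shows that the
analogous statement fails for a ternary cubic with broad insertions.
\medskip

Section~2 proves the properties of the localized class of~\cite{PV} that we
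need. Section~3 attaches a Chow motive to a singularity and decomposes its
diagonal. Section~4 contains the residue construction, Section~5 the axioms,
and Section~6 the two examples. We do not treat integer coefficients or gauge
groups of positive dimension. Nor do we compare the cohomology class of $c$
with the other constructions in broad sectors.
\medskip

\noindent\emph{Conventions.}
Schemes are quasi-projective over $\C$. Chow groups and Grothendieck groups of
coherent sheaves have rational coefficients. An \emph{orbifold} is a smooth
separated Deligne--Mumford stack with quasi-projective coarse space, and $T$
always denotes an orbifold. An orbifold is a quotient stack~\cite{Kr}.
By~\cite{EG} and Jouanolou's trick it has \emph{affine approximations}: smooth
affine schemes which are affine bundles over open subsets of vector bundles on
it, with complement of arbitrarily large codimension. Pull-back to an
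approximation is bijective on Chow groups in any given range of codimensions.
We use this without comment to extend constructions and identities compatible
with pull-back from schemes to orbifolds. We write $\int_Y$ for the push-forward
along a proper factor $Y$, and we omit Tate twists. Bivariant classes commute
with the action of correspondences between orbifolds.

\section{Localized Euler class}

\subsection{Koszul data}

A \emph{Koszul datum} on a scheme $X$ consists of a vector bundle $B$ of rank
$b$, a section $s$ of $B$ and a section $\sigma$ of $B^\vee$. Its
\emph{potential} is the function $\sigma(s)$. Its \emph{support} is the common
zero locus $X_0$ of $s$ and $\sigma$. The odd operator
$\partial=\iota_s+\sigma\wedge$ on $K=\Lambda^\bullet B^\vee$ has square
$\sigma(s)$.

Suppose the potential is zero. Then $(s,\sigma)$ is an isotropic section of
$B\oplus B^\vee$, and $K$ is its spinor complex, which is locally contractible
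off $X_0$. Using the localized Chern character of~\cite{PV}, put
$$e(s,\sigma)=\td(B)\cdot\ch_{X_0}^X(K)\in A^*(X_0\to X).$$
We need the following facts.

\begin{enumerate}
\item[(E1)] The bivariant class $e(s,\sigma)$ commutes with base change and is
homogeneous of degree $b$ \cite[Proposition 2.3, Theorem 3.2]{PV}.

\item[(E2)] Let $X$ be a variety and $B'\subset B$ a subbundle such that
$s\bmod B'$ is a regular section with zero scheme $X'$. If the datum
$(B',s,\sigma|_{B'})$ on $X'$ still has support $X_0$, then
$e(s,\sigma)\cap[X]=e(s,\sigma|_{B'})\cap[X']$. This is
\cite[Theorem 3.1]{PV} for the isotropic subbundle $(B/B')^\vee$.

\item[(E3)] The operation $e(s,\sigma)\cap$ does not change if $\sigma$ is
multiplied by a nonzero constant. It does not change if $\sigma$ is replaced by
a section $\sigma'$ with $\sigma'(s)=0$ which agrees with $\sigma$ at all zeros
of $s$.
\end{enumerate}
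To obtain (E3), apply (E1) to the families $t\sigma$, $t\ne0$, and
$(1-t)\sigma+t\sigma'$, which have constant support.

\subsection{Riemann--Roch}

For a coherent sheaf $\FF$ on $X$ put
$$\vartheta(\FF)=[H^+(K\otimes\FF)]-[H^-(K\otimes\FF)]\in K_0(X_0).$$
Let $\tau$ be the Riemann--Roch isomorphism of \cite[Ch.\ 18]{F}. Formulas of
the following type are due to Chiodo~\cite{Ch} and to Oh and
Sreedhar~\cite{OS}. We prove the version that we use.

\begin{lem}\label{rr}
If the potential is zero, then
$e(s,\sigma)\cap\tau(\FF)=\td(B)\cap\tau(\vartheta(\FF))$.
\end{lem}

\begin{proof}
Both sides are additive in $\FF$ and commute with projective push-forward. For
$\vartheta$, the latter follows from the two spectral sequences of a finite
\v Cech resolution of $K\otimes\FF$. By d\'evissage and resolution of
singularities we may assume that $X$ is a smooth variety, that $\FF=\OO_X$, and
that $(s,\sigma)$ is zero or has a Cartier divisor $D$ as its zero scheme. In
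the first case both sides equal $\td(B)\ch(K)\td(X)$.

In the second case $(s,\sigma)$ is the canonical section of an isotropic line
subbundle $M=\OO(D)$ of $B\oplus B^\vee$. Put $K_M=K/MK$. The first step in the
proof of \cite[Theorem 3.2]{PV} gives
$$\ch^X_D(K)\cap[X]=-\td(M^{-1})^{-1}\ch(K_M)\cap[D].$$
On the other hand, $\partial$ has kernel $MK$ and image $MK(-D)$, and $MK$ is
$M\otimes K_M$ with the parity reversed. Therefore
$$\tau(\vartheta(\OO_X))=-\ch(M)\td(M)^{-1}\ch(K_M)\td(X)\cap[D].$$
It remains to note that $\ch(M)\td(M)^{-1}=\td(M^{-1})^{-1}$.
\end{proof}

\begin{cor}\label{product}
For data with zero potential on $X$ and $X'$ one has
$$e(s\oplus s',\sigma\oplus\sigma')\cap(\xi\times\xi')
=(e(s,\sigma)\cap\xi)\times(e(s',\sigma')\cap\xi').$$
\end{cor}

\begin{proof}
Exterior products are preserved by $\vartheta$, by the K\"unneth formula, and
by $\tau$ \cite[Example 18.3.1]{F}.
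\end{proof}

For a function $f$ on $X$, let $f^!:A_*(X)\to A_{*-1}(f^{-1}(0))$ be the Gysin
map. The next statement generalizes the vanishing theorems of~\cite{P}.

\begin{cor}\label{vanish}
Take a Koszul datum on $X$ with potential $f$ and restrict it to $f^{-1}(0)$.
Then $e(s,\sigma)\cap f^!\xi=0$ for all $\xi\in A_*(X)$.
\end{cor}

\begin{proof}
We may assume that $X$ is a variety and $\xi=[X]$. If $f=0$ then $f^!\xi=0$.
Otherwise $\partial$ is injective on $K$. If $\partial x=fy=\partial^2y$ then
$x=\partial y$, so $K/fK$ is exact. By Lemma~\ref{rr}, $e(s,\sigma)$ kills
$\tau(\OO_X/f)$. Being homogeneous, it kills the top component $f^![X]$.
\end{proof}

\subsection{Homogeneous data}

Let $X$ be the total space of a nonzero vector bundle $A$ on a smooth scheme
$S$, and let $B=\bigoplus_{0<w<d}B_w$ be pulled back from $S$. Suppose that the
$w$-th components of $s$ and $\sigma$ are homogeneous along the fibers, of
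degrees $w$ and $d-w$. Suppose also that the potential is zero and that the
support is the zero section. Let $p:\P(A)\to S$ be the bundle of lines in $A$.

\begin{lem}\label{homog}
If the zero scheme $R\subset\P(A)$ of $s$ has pure codimension $b-1$, then
$$e(s,\sigma)\cap[X]=-d\,p_*[R]+P,$$
where $P$ is a universal polynomial in the Chern classes of $A$ and the $B_w$.
\end{lem}

\begin{proof}
We compute on the blow-up $\wt X$ of the zero section. It is the total space of
$\ell=\OO_{\P(A)}(-1)$, with tautological section $t$. Put
$$B'=\bigoplus B_w\otimes\ell^{-w},\qquad u=\bigoplus t^w:B'\to B.$$
Then $s=u(s')$ and $\sigma\circ u=t^d\sigma'$. Here $s'$ and
$\sigma':B'\to\ell^{-d}$ come from $\P(A)$, have no common zero, and satisfy
$\sigma'(s')=0$. Let $K'$ be the complex of the datum $(B',s',t^d\sigma')$.

The map $\Lambda^\bullet u^\vee:K\to K'$ is an injective map of complexes. Its
cokernel $Q$ is supported on $\P(A)$, and the class $q=[Q^+]-[Q^-]$ in
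$K_0(\P(A))$ is a universal expression in $\ell$ and the exterior powers of the
$B_w^\vee$.

The complex $K'$ is exact off $R$. Near a point of $R$ the map $\sigma'$ is
surjective, and $s'$ is a regular section of its kernel. So $K'$ is locally the
tensor product of the Koszul complex of this section with $t^d:\OO\to\OO$,
placed in degrees $0,1$. Its cohomology is odd and locally equal to
$\OO_R[t]/(t^d)$. Lemma~\ref{rr} now gives
$$e(s,\sigma)\cap[\wt X]=-d[R]-\td(B)\td(\ell)^{-1}\ch(q)
+(\text{terms of dimension}<\dim R).$$
Take the component of dimension $\dim R$ and push it forward to $S$.
\end{proof}

\section{The motive of a singularity}

\subsection{Reduced Chow groups}

Fix $d$. By a \emph{singularity} we mean a vector space $U$ of dimension
$N\ge0$, with a $\C^*$-action of positive weights, and a polynomial $f$ such
that $f(t\cdot x)=t^df(x)$ and the critical locus of $f$ is the origin. All
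weights are then less than $d$. Put $Z=f^{-1}(0)$ and
$$\Ab_f(T)=A_*(T\times Z)/f^!A_*(T\times U).$$
If $f'$ vanishes on the support of $\xi'$, then
$f^!\xi\times\xi'=(f\oplus f')^!(\xi\times\xi')$. Hence there is an exterior
product $\Ab_f(T)\otimes\Ab_{f'}(T')\to\Ab_{f\oplus f'}(T\times T')$.

Let $N>0$. Then $Y=[(Z\setminus0)/\C^*]$ is a proper orbifold of dimension
$m=N-2$, which is empty if $N=1$. The total space $\wt Z$ of $\OO_Y(-1)$ has a
finite map to $Y\times Z$, given by $(x,t)\mapsto([x],t\cdot x)$. Let
$I\in A_{N-1}(Y\times Z)$ be the image of $[\wt Z]$. With $h=c_1(\OO_Y(1))$ and
$\Delta_Y=\Delta_*[Y]$, define classes on $Y\times Y$ by
\begin{equation}\label{proj}
\Pi=\Delta_Y-\frac{1}{\int_Yh^m}\sum_{k=0}^m h^k\times h^{m-k},\qquad
\eta=-d\,\Pi,\qquad \eta^\vee=-\frac1d\,\Pi .
\end{equation}
The correspondence $\Pi$ is a projector which kills all powers of $h$. Thus
$M=(Y,\Pi)$ is a Chow motive, the primitive motive of $Y$, and $\eta$ is a
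perfect pairing on it with inverse $\eta^\vee$.

For $N=0$ we let $Y$ be a point and put $I=\Pi=\eta=\eta^\vee=1$.

\begin{lem}\label{onto}
The map $I_*:A^*(T\times Y)\to\Ab_f(T)$ is surjective. If $N>0$, it kills
$\xi\times h^k$ for all $\xi\in A^*(T)$ and $k\ge0$. In particular
$I_*\Pi=I_*$.
\end{lem}

\begin{proof}
The case $N=0$ is trivial. If $N=1$, then $f^!(\xi\times[U])$ is a nonzero
multiple of $\xi\times[0]$, so $\Ab_f(T)=0$. Let $N\ge2$. The closure of a
nonzero orbit in $Z$ is a finite image of $\A^1$, so $[0]=0$ in $A_0(Z)$. Hence
removing $T\times0$ does not change $A_*(T\times Z)$. On the complement, $I_*$
is the pull-back to the $\C^*$-torsor $T\times(Z\setminus0)\to T\times Y$. This
map is surjective and kills multiples of $h$. Finally,
$I_*(\xi\times1)=f^!(\xi\times[U])$.
\end{proof}

\subsection{The pairing}

On $U\times U$ consider the Koszul datum
\begin{equation}\label{diag}
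B=U,\qquad s=x-y,\qquad \sigma=\int_0^1df\bigl(y+t(x-y)\bigr)\,dt .
\end{equation}
Its potential is $f(x)-f(y)$ and its support is the origin. By
Corollary~\ref{vanish}, the formula
$\theta(\xi,\xi')=e(s,\sigma)\cap(\xi\times\xi')$ defines a pairing
$$\theta:\Ab_f(T)\otimes\Ab_f(T')\to A_*(T\times T').$$
By Corollary~\ref{product} it is multiplicative for sums of singularities. The
numerical form of the next statement is the computation of Hochster's theta
invariant in~\cite{MPSW,BvS}.

\begin{prop}\label{pairing}
One has $\theta(I,I)=\eta$. The map $I_*:\Pi A^*(T\times Y)\to\Ab_f(T)$ is an
isomorphism.
\end{prop}

\begin{proof}
Only the case $N\ge2$ needs proof. Apply Lemma~\ref{homog} to the rank two
bundle $\wt Z\times\wt Z$ over $Y\times Y$. Outside the zero section, the
equation $x=y$ cuts out the diagonal of $Z\setminus0$. So $R\simeq Y$ has
codimension $N-1$, and $p_*[R]=\Delta_Y$. Thus $\theta(I,I)+d\Delta_Y$ is a
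polynomial in $h\times1$ and $1\times h$. Now apply $\Pi$ in one factor. It
kills this polynomial, and it fixes $\theta(I,I)$ by Lemma~\ref{onto}. This
proves the first assertion. It follows that $\theta(I_*u,I)=-d\,\Pi u$, which
gives injectivity. Surjectivity is Lemma~\ref{onto}.
\end{proof}

\subsection{Decomposition of diagonals}

Let $k\ge2$. The subspaces
$$U_t=\{(t_1\cdot x,\dots,t_k\cdot x):x\in U\}\subset U^k,\qquad t\in\P^{k-1},$$
form a vector bundle. Let $\UU$ be its restriction to the Fermat hypersurface
$\Fer_k=\{\sum t_i^d=0\}$. The function $f^{\oplus k}$ vanishes on $\UU$, so we
have a class $[\UU]\in\Ab_{f^{\oplus k}}(\Fer_k)$. Let $\Delta_k\in A_*(Y^k)$
be the image of $[Y]$ under the diagonal map.

\begin{prop}\label{diagonals}
If $N>0$, then in $\Ab_{f^{\oplus k}}(\mathrm{pt})$ one has
$$\int_{\Fer_k}[\UU]=-(I^{\times k})_*\Delta_k .$$
\end{prop}

\begin{proof}
Let $X=[(\A^k\times(U\setminus0))/\C^*]$ be the total space of
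$\OO(-1)^{\oplus k}$ over the weighted projective stack $\P(U)$. The map
$$X\to U^k,\qquad (t,x)\mapsto(t_1\cdot x,\dots,t_k\cdot x),$$
is proper. It pulls $f^{\oplus k}$ back to $(\sum t_i^d)f(x)$. So the images of
the divisors $\sum t_i^d=0$ and $f(x)=0$ add up to zero in the reduced Chow
group. The first divisor is birational to $\UU$. The second is
$\wt Z\times_Y\dots\times_Y\wt Z$, and its image is
$(I^{\times k})_*\Delta_k$.
\end{proof}

Put $\Delta^\lambda=\{(x,\lambda\cdot x)\}\subset U^2$. For $k=2$ the
proposition and Lemma~\ref{onto} give
\begin{equation}\label{casimir}
\frac1d\sum_{\lambda^d=-1}[\Delta^\lambda]=(I\times I)_*\eta^\vee
\qquad\text{in }\Ab_{f\oplus f}(\mathrm{pt}).
\end{equation}
This also holds, trivially, for $N=0$.

\subsection{Sums of singularities}

Let $f''=f\oplus f'$, and mark the associated objects with primes. By
Proposition~\ref{pairing} there is a unique class
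$\psi\in A^*(Y\times Y'\times Y'')$, fixed by $\Pi''$, with
$I''_*\psi=I\times I'$. The following is a form of the inductive structure of
Shioda and Katsura~\cite{SK}.

\begin{prop}\label{sums}
The correspondence $\psi$ is an isometry from $M\otimes M'$ onto the part of
$M''$ invariant under $\mu_d\times\mu_d$.
\end{prop}

\begin{proof}
The class $I\times I'$ is fixed by $\Pi$, by $\Pi'$, and by $\mu_d\times\mu_d$
acting on $U\oplus U'$. By uniqueness, so is $\psi$. Since $\theta$ is
multiplicative, $\psi$ pulls $\eta''$ back to $\eta\times\eta'$. In terms of
the adjoint, $\psi^\dagger\psi=1$.

Next compare $(\psi\times\psi)_*(\eta^\vee\times{\eta'}^\vee)$ with the average
of ${\eta''}^\vee$ over $\mu_d\times\mu_d$ acting on one factor.
By~\eqref{casimir}, the map $(I''\times I'')_*$ sends both to
$d^{-2}\sum_{\lambda,\lambda'}[\Delta^\lambda\times\Delta^{\lambda'}]$. Pairing
with $I''\times I''$ and using Proposition~\ref{pairing}, we see that they are
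equal. This says that $\psi\psi^\dagger$ is the averaging projector.
\end{proof}

\section{Relative top Chern class with a potential}

\subsection{Linear models}

Let $S$ be a smooth affine scheme and $(U,f)$ a singularity. A \emph{model}
over $S$ consists of a map of vector bundles $s:A\to B$, a surjection
$\ev:A\to U\otimes\OO_S$, and a section $\sigma$ of $B^\vee$ on the total space
of $A$. We require that the Koszul datum $(B,s,\sigma)$ have potential
$-f\circ\ev$ and be supported on the zero section. The map $\ev:A\to U$ is
smooth, so by Corollary~\ref{vanish} we get an operation
\begin{equation}\label{Phi}
\Phi:\Ab_f(T)\to A_*(S\times T),\qquad \Phi(\xi)=e(s,\sigma)\cap\ev^*\xi .
\end{equation}
It commutes with base change in $S$ and with correspondences in $T$.
Differentiating the potential along a fiber at a point $a$ with $s(a)=0$ gives
\begin{equation}\label{deriv}
\sigma(a)\circ s=-df(\ev a)\circ\ev .
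\end{equation}

\begin{lem}\label{submodel}
Let $A'\subset A$ and $B'\subset B$ be subbundles with $s(A')\subset B'$.
Suppose that $A/A'\to B/B'$ is an isomorphism and that $\ev|_{A'}$ is
surjective. Then the restricted data form a model with the same $\Phi$.
\end{lem}

\begin{proof}
We have $A=A'+\ker\ev$, so $B=B'+s(\ker\ev)$. If $s(a)=0$, then $\sigma(a)$
kills $s(\ker\ev)$ by~\eqref{deriv}. So $\sigma(a)|_{B'}=0$ implies
$\sigma(a)=0$, and the support is unchanged. Let $\Xi\subset T\times Z$ be a
subvariety. Since $\ker\ev\to B/B'$ is surjective, $s\bmod B'$ is a regular
section on $\ev^{-1}(\Xi)$, with zero scheme $(\ev|_{A'})^{-1}(\Xi)$. Apply
(E2).
\end{proof}

\begin{lem}\label{unobstructed}
Suppose that $s$ is surjective and that $\ev$ embeds $H=\ker s$ as a subbundle
of $U\otimes\OO_S$. Then $\Phi$ depends only on this subbundle. More precisely,
$\Phi(\xi)=\theta([H],\xi)$, where $[H]\in\Ab_f(S)$.
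\end{lem}

\begin{proof}
As $S$ is affine, there is a subbundle $A'\supset H$ which $\ev$ maps
isomorphically to $U\otimes\OO_S$. By Lemma~\ref{submodel} we may assume that
$A=U\otimes\OO_S$ and $B=A/H$. Then~\eqref{deriv} determines $\sigma$ at the
zeros of $s$, and (E3) gives the first assertion. For the second, note that $f$
vanishes on $H$. So the restriction of~\eqref{diag} to $H\oplus U$, with
$\ev(x,y)=y$, is a model with the same $H$. Its operation is
$\theta([H],\cdot)$.
\end{proof}

\subsection{The residue construction}

From now on $(V,W)$ is a singularity with $V\ne0$, and $J$ is the action of
$e^{2\pi i/d}$ on $V$. Let $G\subset GL(V)$ be a finite group which contains
$J$, preserves $W$ and commutes with $\C^*$. Let $\Gamma$ be the group
generated by $G$ and the image of $\C^*$. It scales $W$ by a character $\nu$
with kernel $G$. For $\gamma\in G$ the pair $(V^\gamma,W|_{V^\gamma})$ is a
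singularity. We write $Y_\gamma$, $I_\gamma$, $M_\gamma$, and so on, for the
objects of Section~3 attached to it.

A \emph{spin curve} is a balanced twisted nodal curve with $n\ge1$ markings, a
$\Gamma$-torsor $P$ on which the stabilizers act faithfully, and an isomorphism
$\nu_*P\simeq\olog$ (cf.~\cite{FJR,PV2}). All our spin curves are
\emph{rigidified}: over each marking we choose a point $e_i$ of $P$ whose image
in $\olog$ has residue $1$ on the coarse curve. In this frame the monodromy is
an element $\gamma_i\in G$. Put
$$U=\bigoplus_iV^{\gamma_i},\qquad f=\bigoplus_iW|_{V^{\gamma_i}}.$$

Take a family of spin curves over a smooth affine $S$, with coarse curve
$\pi:C\to S$. Let $\VV$ be the push-forward of $P\times^\Gamma V$ to $C$. It is
flat over $S$, torsion-free on fibers, and locally free away from the nodes.
The frames give a surjection $\ev$ from $\VV$ to the sum of the $V^{\gamma_i}$
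placed at the markings. Let $\VV^0$ be its kernel. The polynomial $W$ gives a
polynomial map $\VV\to\olog$, and the residue of $W(a)$ at the $i$-th marking
is $W(\ev_ia)$.

Call a relative effective Cartier divisor $D\subset C$ \emph{admissible} if it
misses the nodes and markings and $H^1(\VV^0(D))=0$ on all fibers. A stable
family has such a divisor. Indeed, residues trivialize $\olog^{2k}$ along the
nodes and markings, and for large $k$ this trivialization lifts to a global
section. The section is nonzero on every component of every fiber, and a large
multiple of its divisor is admissible. We also allow unstable families,
provided they have an admissible divisor.

Given $D$, put
$$A=\pi_*\VV(D),\qquad B=\pi_*(\VV(D)/\VV),$$
and let $s:A\to B$ take the polar part. These are vector bundles, and
$\ev:A\to U\otimes\OO_S$ is surjective. Since $B$ is a projective module, we can
choose a linear map $j$ which lifts polar parts to sections of $\VV(D)$ on the
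formal neighborhood of $D$. Define
\begin{equation}\label{residue}
\sigma(a)(b)=\int_0^1\Res_D\,dW\bigl(a-t\,js(a)\bigr)(jb)\;dt .
\end{equation}
The integrand is a polynomial in $a$ and $t$.

\begin{prop}\label{model}
These data form a model. Its operation $\Phi$ does not depend on $D$ or $j$.
\end{prop}

\begin{proof}
The section $a-js(a)$ has no pole along $D$. So the residue theorem gives
$$\sigma(a)(s(a))=\Res_DW(a)-\Res_DW(a-js(a))=-f(\ev a).$$

Suppose that $s(a)=0$ on some fiber. Then $a\in H^0(\VV)$, and $\sigma(a)$ is
the residue pairing with the homomorphism $dW(a):\VV\to\olog$. The residue of
$dW(a)(v)$ at the $i$-th marking is $dW(\ev_ia)(\ev_iv)$, so $dW(a)$ maps
$\VV^0$ to $\omega$. If also $\sigma(a)=0$, then $dW(a)$ vanishes on $D$ and
extends to a homomorphism $\VV^0(D)\to\omega$. This is zero by Serre duality.
The origin is the only critical point of $W$, so $a=0$. Thus we have a model.

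At the zeros of $s$ the value of $\sigma$ does not involve $j$. By (E3), neither
does $\Phi$. If $D\le D'$, the bundles for $D$ are subbundles of those for $D'$
as in Lemma~\ref{submodel}, and the two sections $\sigma$ agree on them at the
zeros of $s$. So $D$ and $D'$ give the same $\Phi$. Any two admissible divisors
can be compared with their sum.
\end{proof}

\subsection{Properties of $\Phi$}

Let a spin curve, possibly disconnected, have markings $p_+,p_-$ with
monodromies $\gamma,\gamma^{-1}$, and let $\lambda^d=-1$. Identifying $e_+$ with
$e_-\lambda$ gives a spin curve with one more node. We call this \emph{gluing
by $\lambda$}.

\begin{prop}\label{properties}
The operations $\Phi$ have the following properties.
\begin{enumerate}
\item[(i)] For a disjoint union of curves, or for a sum of singularities,
$\Phi(\xi\times\xi')=\Phi(\xi)\cdot\Phi(\xi')$.

\item[(ii)] If $\wt\Phi$ and $\Phi$ are the operations before and after gluing
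by $\lambda$, then $\Phi(\xi)=\wt\Phi(\xi\times[\Delta^\lambda])$.

\item[(iii)] Forgetting a marking with monodromy $J$, with or without
stabilization, does not change $\Phi$.

\item[(iv)] Let $\VV'\subset\VV$ be a subsheaf on which $\ev$ is surjective, and
suppose that $\VV/\VV'$ is flat over $S$ and supported at the markings. Then the
same construction applied to $\VV'$ gives
$c_{top}(\pi_*(\VV/\VV'))\cdot\Phi$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) The model is the direct sum of the two models. Apply
Corollary~\ref{product} and restrict to the diagonal of $S$.

(ii) Sections on the glued curve are the sections on the original curve with
$\ev_-=\lambda\cdot\ev_+$. An admissible divisor stays admissible, because the
new $\VV^0$ contains the old one with a quotient of finite length on fibers.
Use the same $D$ and $j$ on both curves. Then $B$ is unchanged, $A$ is the
subbundle $\ev_-=\lambda\cdot\ev_+$ of $\wt A$, and $s,\sigma$ are obtained by
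restriction. The cycles $\ev^*\xi$ and $\wt{\ev}^*(\xi\times[\Delta^\lambda])$
are equal.

(iii) The marking is forgotten in two steps, as in~\cite{FJR}. First $P$ is
twisted at the marking by the central $\C^*$, so that the monodromy becomes
trivial and the point can be unmarked. All weights lie strictly between $0$ and
$d$, so this changes none of $\VV$, $W$ and $\ev$. Next an unstable component is
contracted by a map $\phi$ of twisted curves. The spin structure is a pull-back
under $\phi$, and $R\phi_*\OO=\OO$ (see \cite[Section 9]{AV}). An admissible
divisor on the contracted curve misses the image of the contracted component.
By the projection formula, its preimage is admissible and gives the same model.

(iv) For large $D$, the bundle $B$ is unchanged and $A'\subset A$ is a subbundle
with quotient $\pi_*(\VV/\VV')$. For a subvariety $\Xi$, the preimage of $\Xi$
in $A'$ is cut out in $\ev^{-1}(\Xi)$ by a regular section of this quotient.
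\end{proof}

\section{Witten's top Chern class}

\subsection{The spin virtual class}

Let $\Sp_g(\gb)$ be the stack of connected stable spin curves of genus $g$ with
monodromies $\gb=(\gamma_1,\dots,\gamma_n)$. A spin structure is a section of a
$G$-gerbe over the curve. So, as in~\cite{AJ}, the stack $\Sp_g(\gb)$ is finite
and \'etale over a stack of twisted stable maps~\cite{AV}. It is \'etale over
the stack of twisted curves, and the map $\st:\Sp_g(\gb)\to\mbar_{g,n}$ is
proper and quasi-finite. In particular $\Sp_g(\gb)$ is a proper orbifold.

The operation $\Phi$ commutes with base change, so it is defined over
$\Sp_g(\gb)$. Put $Y_{\gb}=\prod_iY_{\gamma_i}$ and define \emph{Witten's top
Chern class} by
$$c_g(\gb)=\Phi(I_{\gamma_1}\times\dots\times I_{\gamma_n})
\in A^*(\Sp_g(\gb)\times Y_{\gb}).$$
By (E1) its codimension is
$-\chi(\VV)+\sum_{\gamma_i\text{ broad}}(\dim V^{\gamma_i}-1)$.

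\subsection{The axioms}

Gluing by $\lambda$ defines a morphism $\rho_\lambda$ to $\Sp_g(\gb)$, either
from $\Sp_{g-1}(\gb,\gamma,\gamma^{-1})$ or from
$\Sp_{g_1}(\gb_1,\gamma)\times\Sp_{g_2}(\gb_2,\gamma^{-1})$. Accordingly, let
$\wt c$ denote $c_{g-1}(\gb,\gamma,\gamma^{-1})$ or
$c_{g_1}(\gb_1,\gamma)\times c_{g_2}(\gb_2,\gamma^{-1})$.

Consider also a point of $\Sp_0(\gamma,\gamma',J)$. Once the third marking is
forgotten, $dz/z$ trivializes $\olog$ and $P$ becomes flat. Parallel transport
from the first frame to the second is $\lambda\alpha$, where $\lambda^d=-1$,
$\alpha\in G$ and $\gamma'=\alpha\gamma^{-1}\alpha^{-1}$.

\begin{thm}\label{main}
For every pair $(W,G)$ as above, the following statements hold in Chow groups.
\begin{enumerate}
\item \emph{Symmetry.} The collection of classes $c_g(\gb)$ is invariant under
permutations of the markings, and under $G^n$ acting on the frames and on the
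$Y_{\gb}$.

\item \emph{Normalization and concavity.} Let all $\gamma_i$ be narrow. For
$W=x^r$, the class $c_g(\gb)$ is the class of~\cite{PV}. For any $W$, it equals
$c_{top}(R^1\pi_*\VV)$ on a family with $H^0(\VV)=0$ on all fibers.

\item \emph{Vanishing.} The class $c_g(\gb)$ is fixed by each
$\Pi_{\gamma_i}$. If some $\gamma_i$ is broad, the class $\Phi([0])$, defined by
fields that vanish at the markings, is zero.

\item \emph{Cutting edges.} For separating and non-separating nodes,
$$\frac1d\sum_{\lambda^d=-1}\rho_\lambda^*\,c_g(\gb)
=\int_{Y_\gamma\times Y_\gamma}\eta_\gamma^\vee\cdot\wt c .$$

\item \emph{Forgetting tails.} If $2g-2+n>0$, then $c_g(\gb,J)$ is the pull-back
of $c_g(\gb)$. At a point of $\Sp_0(\gamma,\gamma',J)$ the class equals
$(1\times\alpha)_*\eta_\gamma$.

\item \emph{Sums of singularities.} The isometries of Proposition~\ref{sums}
pull the class of $(W\oplus W',G\times G')$ back to the product of the classes
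of $(W,G)$ and $(W',G')$.

\item \emph{Deformation.} As $W$ varies among the $G$-invariant singularities on
$V$, the classes $c_g(\gb)$ are the restrictions of one Chow class on the total
space of the family $\Sp_g(\gb)\times Y_{\gb}$.

\item \emph{Descent.} Replacing $\VV$ by a subsheaf $\VV'$ as in
Proposition~\ref{properties}(iv) multiplies the class by
$c_{top}(\pi_*(\VV/\VV'))$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Changing the $i$-th frame composes $\ev_i$ with an element $\alpha\in G$,
and $\alpha$ carries $I_\gamma$ to $I_{\alpha\gamma\alpha^{-1}}$. The order of
the markings plays no role.

(2) Let $W=x^r$, with any monodromies. The complex $[\ker\ev\to B]$ represents
$R\pi_*\VV^0$. Over an affine base, the morphism from its $r$-th symmetric power
to $\OO[-1]$ used in \cite[Section 5.1]{PV} is a map of complexes. It defines a
section of $B^\vee$ with zero potential. At a zero $a$ of $s$, both this section
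and $\sigma$ are the Serre pairing with $a^{r-1}$, up to nonzero constant
factors. By (E3), the class of~\cite{PV} for $\VV^0$ is $\Phi([0])$. This is
$c_g(\gb)$ when all markings are narrow. For concavity, apply
Lemma~\ref{submodel} with $A'=0$ and with $B'$ a complement to $s(A)$.

(3) By Lemma~\ref{onto}, $\Pi$ fixes the class of $I$ in $\Ab_f(Y)$. The proof
of that lemma shows that $[0]=0$ in $\Ab_f(\mathrm{pt})$ when $N>0$.

(4) Put $\xi=I_{\gamma_1}\times\dots\times I_{\gamma_n}$. By
Proposition~\ref{properties}(ii) and~\eqref{casimir},
$$\frac1d\sum_\lambda\rho_\lambda^*\,c_g(\gb)
=\wt\Phi\Bigl(\xi\times\frac1d\sum_\lambda[\Delta^\lambda]\Bigr)
=\wt\Phi\bigl(\xi\times(I_\gamma\times I_\gamma)_*\eta_\gamma^\vee\bigr).$$
Since $\wt\Phi$ commutes with correspondences, the last expression equals
$\int\eta_\gamma^\vee\cdot\wt\Phi(\xi\times I_\gamma\times I_\gamma)$. Finally
$\wt\Phi(\xi\times I_\gamma\times I_\gamma)=\wt c$, where in the separating case
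we use Proposition~\ref{properties}(i).

(5) The first statement is Proposition~\ref{properties}(iii). For the second,
forget the third marking. The flat bundle $P\times^\Gamma V$ becomes trivial on
a cyclic cover by $\P^1$. So $H^1(\VV)=0$, and $\ev$ identifies $H^0(\VV)$ with
$H=\{(x,\lambda\alpha x):x\in V^\gamma\}$. Another model with this $H$ is the
datum~\eqref{diag} for $V^\gamma$, with the sign of $\sigma$ changed and with
$\ev(x,y)=(x,\lambda\alpha y)$. The class $I_\gamma$ is invariant under
$\lambda$. By Lemma~\ref{unobstructed} our class is
$(1\times\alpha)_*\theta(I_\gamma,I_\gamma)$, and Proposition~\ref{pairing}
applies.

(6) This follows from Proposition~\ref{properties}(i) and the equality
$I''_*\psi=I\times I'$.

(7) The class is $e(s,\sigma)\cap[A\times_U\prod_i\wt Z_{\gamma_i}]$, where the
product runs over the broad markings. The data $A,B,s,\ev$ do not depend on $W$,
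and $\sigma$ is linear in $W$. The fiber products form a smooth family, and
$e(s,\sigma)$ commutes with restriction to its fibers.

(8) This is Proposition~\ref{properties}(iv).
\end{proof}

\begin{rem}
The class $e(s,\sigma)$ computes the cosection localized Gysin map of Kiem and
Li; see \cite[Section 5]{CLL} and~\cite{KO}. At the zeros of $s$,
formula~\eqref{residue} is the cosection of~\cite{CLL}. So for diagonal $G$ and
narrow markings $c_g(\gb)$ is their class, and (4) gives its factorization
along broad nodes.
\end{rem}

\subsection{Field theory in Chow motives}

Put $\mathbf H=(\bigoplus_{\gamma\in G}M_\gamma)^G$. It has the perfect pairing
$\eta=\sum\eta_\gamma$, where $\eta_\gamma$ pairs $M_\gamma$ with
$M_{\gamma^{-1}}$. For broad $\gamma$, the cohomology of $M_\gamma$ is the
$J$-invariant vanishing cohomology of $W|_{V^\gamma}$ (see~\cite{St}). So
$\mathbf H$ lifts the state space of~\cite{FJR}. Let $r_\gamma$ be the order of
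$\gamma$, and set
$$\Omega_g(\gb)=|G|^{1-g-n}\,r_{\gamma_1}\cdots r_{\gamma_n}\;\st_*c_g(\gb)
\in A^*(\mbar_{g,n}\times Y_{\gb}).$$
By (1) and (3), these classes define symmetric correspondences from
$\mathbf H^{\otimes n}$ to $\mbar_{g,n}$.

\begin{cor}\label{cohft}
The correspondences $\Omega$ satisfy the axioms of a cohomological field theory
modulo rational equivalence, with pairing $\eta$ and unit $1\in A^0(Y_J)$. That
is, the pull-back of $\Omega$ under a gluing map is the contraction with
$\sum\eta_\gamma^\vee$ of the class of the cut curve, $\Omega_g(\gb,J)$ is the
pull-back of $\Omega_g(\gb)$, and $\Omega_0(\cdot,\cdot,J)=\eta$ on $\mathbf H$.
\end{cor}

\begin{proof}
Pull the flat map $\st$ back along a gluing map. The locus where the
distinguished node has a stabilizer of order $r$ appears with multiplicity $r$.
The choice of a frame at this node is a cover of degree $|G|/r$ of the reduced
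locus. For any fixed $\lambda$, this cover is the union of the sources of
$\rho_\lambda$ over all $\gamma$ of order $r$. Hence the pull-back of
$\st_*c_g(\gb)$ is
$$\sum_{\gamma\in G}\frac{r_\gamma^2}{|G|}\,\st_*\rho_\lambda^*\,c_g(\gb).$$
Averaging over $\lambda$ and using (4) gives the gluing axiom.

The map $\Sp_g(\gb,J)\to\Sp_g(\gb)\times_{\mbar_{g,n}}\mbar_{g,n+1}$ has degree
$|G|/r_J$, so (5) gives the unit axiom. Finally, the union over $\gamma'$ of the
stacks $\Sp_0(\gamma,\gamma',J)$ has degree $|G|^2/(r_\gamma^2r_J)$, and $G$
acts transitively on the choices of the second frame. By (5),
$$\Omega_0(\gamma,\cdot,J)=\frac1{|G|}\sum_{\alpha\in G}(1\times\alpha)_*\eta_\gamma,$$
which is $\eta$ on the invariants.
\end{proof}

\section{Cycles invisible in cohomology}

In this section $W$ is homogeneous of degree $d\ge3$, with all weights equal to
one, and $G=\mu_d$. Then $\VV=L\otimes V$ for a rank one sheaf $L$. The only
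broad element is $1$, and $Y=Y_1$ is a smooth hypersurface in $\P(V)$.

\subsection{The small diagonal}

\begin{thm}\label{fourpoint}
In $A^*(Y^3)$ one has
$$\int_{\mbar_{0,4}}\Omega_0(1,1,1,J^2)=d\cdot\Pi^{\otimes3}\Delta_3 .$$
\end{thm}

\begin{proof}
Put $\Sp=\Sp_0(1,1,1,J^2)$. On a smooth curve $L$ has degree $0$. On a singular
curve the node is narrow. There $L$ is the sum of $\OO$ on the component with
two broad markings and $\OO(-1)$ on the other. So $H^1(L)=0$ everywhere, and
evaluation embeds $\pi_*L$ as a line subbundle of $\OO^3$. By the residue
theorem this gives a map $\Sp\to\Fer_3$. The subbundle
$H=\pi_*\VV\subset V^3\otimes\OO$ is the pull-back of $\UU$.

Place the markings at $z_1,z_2,z_3,\infty$. The $d$-th power of a section of $L$
is a multiple of $dz/\prod(z-z_i)$. Its residues are proportional to
$(z_2-z_3:z_3-z_1:z_1-z_2)$, so they identify $\mbar_{0,4}$ with a line in
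$\P^2$. The $d$-th power map from $\Fer_3$ to this line has degree $d^2$. Hence
$\Sp\to\Fer_3$ has degree $\deg(\st)/d^2$. Also $\deg(\st)=d^3/r_{J^2}$, so
$\Omega_0=\st_*c_0/\deg(\st)$.

By Lemma~\ref{unobstructed}, $c_0=\theta([H],I^{\times3})$.
Propositions~\ref{diagonals} and~\ref{pairing} and the multiplicativity of
$\theta$ now give
$$\int_{\mbar_{0,4}}\Omega_0
=-\frac1{d^2}\,\theta\bigl((I^{\times3})_*\Delta_3,I^{\times3}\bigr)
=-\frac{(-d)^3}{d^2}\,\Pi^{\otimes3}\Delta_3 .$$
This is the asserted formula.
\end{proof}

\begin{cor}\label{ceresa}
For $W=x^4+y^4+z^4$, the class in Theorem~\ref{fourpoint} is homologically
trivial, and no nonzero multiple of it is algebraically equivalent to zero.
\end{cor}

\begin{proof}
Its cohomology class has even degree and lies in $H^1(Y)^{\otimes3}$, so it
vanishes. Work modulo algebraic equivalence. Then $h/d$ is a point $o$ of the
curve $Y$, and $\Pi^{\otimes3}\Delta_3$ is the modified diagonal of Gross and
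Schoen~\cite{GS}. Embed $Y$ in its Jacobian using $o$. The sum map takes the
modified diagonal to
$$3_*[Y]-3\cdot2_*[Y]+3[Y]=\sum_{k\ge0}(3^{k+2}-3\cdot2^{k+2}+3)\,[Y]_{(k)},$$
where $[Y]_{(k)}$ are the components of $[Y]$ in Beauville's eigenspace
decomposition~\cite{Be}. The coefficients with $k\ge1$ are nonzero. If our class
vanished, all $[Y]_{(k)}$ with $k\ge1$ would vanish, and so would the Ceresa
cycle $[Y]-(-1)_*[Y]$. But Bloch~\cite{Bl} proved that the Ceresa cycle of the
Fermat quartic has infinite order modulo algebraic equivalence.
\end{proof}

\subsection{A non-tautological class}

Let $W$ be a ternary cubic, so that $Y$ is a curve of genus one. Take $g=1$ and
$\gb=(1,\dots,1,J^2)$, with ten broad markings. Then $\chi(\VV)=9$, and
$\Omega_1(\gb)$ has codimension $11$ in $\mbar_{1,11}\times Y^{10}$.

\begin{thm}\label{nontaut}
For very general $W$ and $y=(y_1,\dots,y_{10})\in Y^{10}$, the restriction of
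$\Omega_1(\gb)$ to $\mbar_{1,11}\times\{y\}$ is a zero-cycle which does not lie
in the tautological ring.
\end{thm}

\begin{proof}
Let $\ell_i\subset V$ be the line corresponding to $y_i$. Let $q\in Y$ be the
point with $\OO_Y(\sum y_i-q)\simeq\OO_Y(3)$. We may assume that
$y_1,\dots,y_{10},q$ are distinct. They define a point
$x=(Y,y_1,\dots,y_{10},q)$ of $\MM_{1,11}$. Every point of $\MM_{1,11}$ arises
in this way, since every line bundle of degree $9$ on a curve of genus one is a
cube.

The class in question is a positive multiple of
$\st_*\Phi([\ell_1\times\dots\times\ell_{10}])$. We compute it over smooth
curves, on an affine approximation. There it is given by $e(s,\sigma)\cap[A']$,
where $A'=\ev^{-1}(\bigoplus\ell_i)$. We have $\rk B-\rk A'=20-9=11$.

A zero of $s$ in $A'$ is a spin curve $(C,z_1,\dots,z_{11},L)$ with a section
$a\in H^0(L)\otimes V$ such that $a(z_i)\in\ell_i$ for $i\le10$. Here
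$$L^3\simeq\OO_C(z_1+\dots+z_{10}-z_{11}),$$
so $L$ has degree $3$. View $a$ as a $3\times3$ matrix. If it is singular, then
$a$ takes values in a plane of $V$. This plane contains at most three of the
$\ell_i$. So $a$ has at least seven zeros, and $a=0$.

If $a$ is nonsingular, it embeds $C$ as a plane cubic and sends $z_i$ to $y_i$.
By B\'ezout's theorem this cubic is $Y$. So $L=\OO_Y(1)$, and the pointed curve
is $x$. Conversely, such a section exists over $x$. For a given spin curve it is
unique up to a scalar, since every pencil of matrices has a singular member.

Thus the zero scheme of $s$ in $\P(A')$ is nonempty, lies over $x$, and has pure
codimension $11+\rk A'-1=\rk B-1$. The bundle $A/A'$ is trivial, so the Chern
classes of $A'$ and $B$ depend on neither $W$ nor $y$. By Lemma~\ref{homog}, the
restriction of our class to $\MM_{1,11}$ is
$$P-m\,[x],$$
where $m>0$ and $P$ is a zero-cycle independent of $W$ and $y$.

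Tautological zero-cycles form a finite-dimensional space. Choose a proper closed
subset $N\subset\mbar_{1,11}$ which contains the boundary and supports all of
them and $P$. If our class is tautological, then $[x]$ is rationally equivalent
to a cycle supported on $N$. The points $x$ with this property form a countable
union of closed subsets. By the theorem of Mumford and Roitman
\cite[Ch.\ 10]{V}, a smooth projective variety whose zero-cycles are all
supported on a proper closed subset has no nonzero holomorphic form of top
degree. But the cusp form of weight $12$ defines such a form on a resolution of
the coarse space of $\mbar_{1,11}$. So a very general $x$ does not have this
property.
\end{proof}

\end{document}
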